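\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\N}{\mathbb N}
\newcommand{\im}{\mathrm i}\newcommand{\e}{\varepsilon}\newcommand{\fm}{\mathfrak m}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}\newcommand{\cM}{\mathcal M}\newcommand{\cW}{\mathcal W}
\newcommand{\bD}{\mathbf D}

\title[Instability of the 1d NLS in Sobolev spaces]{Lyapunov instability and optimal Sobolev stability times for the 1d NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
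\begin{abstract}
For the nonlinear Schr\"odinger equation on the circle with a random convolution potential, solutions of size $\delta$ in $H^p$ are known to keep that size for a time $\delta^{-cp}$. We prove that this is optimal. For every nonzero analytic nonlinearity, almost every potential and all large $p$, some solution of size $\delta$ exceeds $4\delta$ before time $\delta^{-Cp}$. If the nonlinearity is not purely cubic, then for almost every potential and every $p>1$ there are arbitrarily small solutions which become arbitrarily large in $H^p$. Thus the origin is Lyapunov unstable although its frequencies are Diophantine.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The equations studied in this paper are
\begin{equation}\label{NLS}
\im u_t+u_{xx}-V*u+f(|u|^2)u=0,\qquad x\in\T=\R/2\pi\Z,
\end{equation}
where $V*u=\sum_jV_ju_je^{\im jx}$ for $u=\sum_ju_je^{\im jx}$. The function $f$ is real analytic near $0$, with $f(0)=0$ and $f\not\equiv0$. When $f$ is linear, \eqref{NLS} is the cubic NLS. The potential belongs to $[-\frac12,\frac12]^\Z$, which carries the product Lebesgue measure $\mathbb P$. For almost every $V$ the frequencies $\omega_j=j^2+V_j$ satisfy Bourgain's Diophantine condition \cite{Bo05}, \cite[Lemma 4.1]{BMP}: for some $\gamma_0>0$,
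\begin{equation}\label{dioph}
|\omega\cdot k|>\gamma_0\prod_j\big(1+k_j^2\langle j\rangle^2\big)^{-1}
\quad\text{for all finitely supported }k\in\Z^\Z\setminus\{0\}.
\end{equation}
Here $\langle j\rangle=\max\{1,|j|\}$. We write $|u|_p^2=\sum_j\langle j\rangle^{2p}|u_j|^2$ and normalize the measure of $\T$. Conservation of mass and energy keeps small $H^1$ data small forever. For $p>1$ the natural quantity is the following one, taken from \cite{BMP}.

\begin{defn}
The \emph{stability time} $T_p(\delta)$ is the supremum of the $T$ such that every solution with $\|u(0)\|_{L^2}+\|\partial_x^pu(0)\|_{L^2}\le\delta$ satisfies $\|u(t)\|_{L^2}+\|\partial_x^pu(t)\|_{L^2}\le4\delta$ for $|t|\le T$.
\end{defn}

The norm in this definition lies between $|u|_p$ and $2|u|_p$.

Near a Diophantine elliptic equilibrium with finitely many degrees of freedom, the analogous time is at least exponential in a power of $1/\delta$. For PDEs in a fixed Sobolev space only polynomial lower bounds are available. They go back to Bourgain \cite{Bo96} and Bambusi--Gr\'ebert \cite{BG}; see also \cite{LX}. Biasco, Massetti and Procesi \cite[Theorem 1.1]{BMP} made the dependence on $p$ explicit. In the present setting their theorem says that, under \eqref{dioph} and for $p\in1+15\N$, $p>1$,
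\begin{equation}\label{lower}
T_p(\delta)\ge c(f,\gamma_0,p)\,\delta^{-2-2(p-1)/15}\qquad\text{for all small }\delta.
\end{equation}
They also raise the problem of upper bounds. In analytic and Gevrey classes the known times are longer \cite{Bo04,FG,BMP,BCGW}, and many small solutions are almost periodic \cite{Bo05,BCGP}.

Instability results have so far required resonant or almost resonant frequencies. On the circle with $V=0$, the quintic NLS has solutions which exchange energy among a few modes \cite{GT,HP}. On $\T^2$, growth from arbitrarily small to arbitrarily large $H^p$ norm was found by Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}. It was quantified in \cite{GK}, and Chen \cite{Ch} recently obtained unbounded orbits. Guardia \cite{Gu} and Giuliani \cite{Gi} allow a convolution potential on $\T^2$. For data small in $H^p$, however, the potential must be smoother than $H^{2p}$, so that the resonances of the Laplacian survive. Yu and Li \cite{YL} proved upper bounds on stability times in Gevrey and logarithmic classes, for nonlocal equations whose spectrum and nonlinearity are built for that purpose. To our knowledge it was not known whether $T_p(\delta)$ is finite for \eqref{NLS} with a typical potential.

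\subsection{The instability results}

\begin{thm}[Optimal stability time]\label{thmA}
For every $f$ there is $C=C(f)$ such that, for almost every $V$, every $p\ge50$ and all sufficiently small $\delta$,
\[
T_p(\delta)\le\delta^{-Cp}.
\]
In particular, if also $p\in1+15\N$, then $\delta^{-2p/15}\le T_p(\delta)\le\delta^{-Cp}$ for all sufficiently small $\delta$.
\end{thm}

\begin{thm}[Lyapunov instability]\label{thmB}
Assume that $f$ is not linear. For almost every $V$ and every $p>1$ the following hold.
\begin{enumerate}
\item For all $\delta,K>0$ there are a smooth global solution and a time $T>0$ with $|u(0)|_p\le\delta$ and $|u(T)|_p\ge K$.
\item For every $K>1$ and all sufficiently small $\delta$ there is a smooth global solution with $|u(0)|_p\le\delta$ and $|u(T)|_p\ge K\delta$, where $0<T\le\delta^{-C}$ and $C=C(f,p,K)$.
\end{enumerate}
\end{thm}

\begin{rmk}
1. The equation is fixed before $\delta$ is chosen, and no resonance is imposed on $V$. Both signs of $f$ are allowed. Theorem \ref{thmB} covers the quintic model of \cite{Bo05}, and its range $p>1$ cannot be enlarged to $p=1$.

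2. Functions of one variable form an invariant subspace on $\T^d$. Hence the solutions constructed here also exist for almost every $V\in[-\frac12,\frac12]^{\Z^d}$.

3. We do not treat the decaying potentials and $x$-dependent nonlinearities which are also allowed in \cite{BMP}. We do not construct unbounded orbits or find the best constant $C$. For the cubic NLS we prove Theorem \ref{thmA} but not Theorem \ref{thmB}.
\end{rmk}

\subsection{The transfer theorem}
Write $F(y)=-\int_0^yf=\sum_{k\ge2}F_ky^k$. Let $n_0$ be the least $k$ with $F_k\ne0$. Let $n$ be the least $k\ge3$ with $F_k\neq0$, and put $n=3$ if $f$ is linear. Thus $n_0\in\{2,n\}$. Set
\[
\lambda_p=\frac{(n-1)2^{2p}+(n-2)^{2p}}{n^{2p}}.
\]
This is decreasing in $p$, and $\lambda_1=1$. Both theorems follow from the next one.

\begin{thm}[Transfer]\label{thmC}
For almost every $V$ the following holds. Let $m\ge1$ be an integer, $p>1$ and $0<y_0<\frac12$. If $f$ is linear, assume $m=1$ and $p\ge50$. Put
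\[
r=n^m,\qquad b=\big\lceil\max\{4n(r+2),(p-1)^{-1}\}\big\rceil .
\]
Then for all sufficiently small $\e\in2^{-\N}$ and all $B\in[\e^{1/2},\e^{-1}]$ there are a smooth global solution of \eqref{NLS} and a time $0<T\le\e^{-3rbp}$ such that
\[
|u(0)|_p^2\le2(\lambda_p^m+y_0)B,\qquad |u(T)|_p^2\ge B/3 .
\]
\end{thm}

\subsection{About the proof}
The growth comes from a single resonance, in which $r$ quanta at high frequencies merge into one quantum at a much higher frequency and $r-1$ quanta at frequency $0$. The corresponding small divisor never vanishes. Among polynomially many rescaled copies of the resonance, however, there is one whose divisor can be cancelled by the nonlinear frequency shift of mode $0$.

The main obstacle is the twist. If the high modes have actions of size $\beta$, the resonant term has size at most $\beta^{(r+1)/2}$. The transfer changes the integrable part of the Hamiltonian by an amount of order $\beta^2$, and the relevant quadratic form is definite. So conservation of energy stops the transfer almost at once. This is the confinement mechanism of Nekhoroshev \cite{Ne}.

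We remove the obstacle with $r+1$ auxiliary resonances at an intermediate frequency, which we call \emph{modulators}. They share mode $0$ with the main resonance, and we keep them near a partially hyperbolic equilibrium. This equilibrium moves as the transfer proceeds, which modifies the effective energy. With suitable amplitudes, the effective energy is constant along the transfer up to order $r+2$. The weak resonant term then produces a drift of order one, as in a non-steep system.

Several ingredients have precedents. For $n=3$ the basic resonance $(2,2,-1)\to(3,0,0)$ is that of \cite{GT}. Its iteration follows the generations of \cite{CKSTT}. A tree of resonances fed by a background with tuned actions appears in \cite{Ch}, and partial normal forms adapted to a finite set of modes are used, for instance, in \cite{Gi}. In \cite{YL} a detuning is cancelled by a term inserted in the Hamiltonian; here the equation has to produce that term itself. Each modulator is a copy of the second fundamental model of resonance \cite{HL}. Slow drift governed by a hyperbolic family of a fast subsystem is studied in \cite{BrG}.

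\section{Functional setting and resonant sets}

\subsection{Hamiltonians}
Equation \eqref{NLS} is $\dot u=X_H(u)=-\im\partial_{\bar u}H$, with
\[
H=H_2+\frac1{2\pi}\int_\T F(|u|^2)\,dx,\qquad H_2=\sum_j\omega_j|u_j|^2 .
\]
We put $\{G,G'\}=dG\cdot X_{G'}$. The equation is invariant under phase rotations, under translations, and under the time reversal $u_j(t)\mapsto\overline{u_j(-t)}$.

Let $\mathcal P_d$ be the space of real valued polynomials
\[
G=\sum_{j_1+\dots+j_d=l_1+\dots+l_d}G_{\mathbf j,\mathbf l}\,z_{j_1}\cdots z_{j_d}\bar z_{l_1}\cdots\bar z_{l_d}
\]
with symmetric coefficients and $\|G\|=\sup|G_{\mathbf j,\mathbf l}|<\infty$. The following standard bounds come from Young's inequality and momentum conservation (compare \cite[Section 2]{BCGW}). For $\mathcal E=\ell^1$ or $\mathcal E=H^s$, $s\ge0$,
\begin{equation}\label{alg}
\|X_G(z)\|_{\mathcal E}\le C\|G\|\,\|z\|_{\ell^1}^{2d-2}\|z\|_{\mathcal E},\qquad \|\{G,G'\}\|\le C\|G\|\,\|G'\| .
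\end{equation}
Every monomial is a product of actions $I_j=|z_j|^2$ and of
\[
z^k:=\prod_{k_j>0}z_j^{k_j}\prod_{k_j<0}\bar z_j^{-k_j}
\]
for a unique $k\in\Z^\Z$, which we call its \emph{harmonic}.

\subsection{Conventions}
We fix integers $m\ge1$, $r=n^m$, $a=r+2$, $b\ge4na$ and $R\ge40rb$, with $m=1$ if $f$ is linear. We also fix a small $\eta>0$. The parameter $\e$ tends to zero in $2^{-\N}$, and
\begin{equation}\label{basic}
\gamma=|\log_2\e|^{-2},\qquad J=\e^{3/2},\qquad g=-2\binom{n_0}{2}^2F_{n_0}\e^{n_0-2}.
\end{equation}
Constants $c,C>0$ and the symbols $O,o$ may depend on the fixed data, but not on $V$ or on the configuration defined below. We write $X\lesssim Y$ for $|X|\le C\gamma^{-C}Y$.

\subsection{Resonant sets}
Put $s_i=2i+1$ for $0\le i\le r$. The \emph{low modes} are $\Lambda_0=\{-1,0,s_0,\dots,s_r\}$. A \emph{configuration} is a list of integers $(A_0,\dots,A_r,N)$ with
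\[
1\le A_i\,\e^a(2n)^{-i}\le\tfrac54,\qquad 1\le N\e^b\le1+\tfrac1{2r}.
\]
It determines $r+2$ resonances, each given by a list of inputs and a list of outputs.

\emph{The modulators.} For $0\le i\le r$ take
\begin{align*}
\text{inputs: }&\quad 2A_i-s_i,\qquad 2A_i\ \ (n-2\text{ times}),\qquad s_i-(n-2)A_i;\\
\text{outputs: }&\quad o_i:=nA_i-s_i,\qquad s_i,\qquad 0\ \ (n-2\text{ times}).
\end{align*}
Both lists have sum $nA_i$ and sum of squares $(nA_i-s_i)^2+s_i^2$.

\emph{The main resonance.} The list $(2,\dots,2,2-n)$ with $n$ entries has sum $n$ and sum of squares $n^2$. Let $S_*$ be the multiset of the $r$ products $Nt_1\cdots t_m$, where each $t_l$ runs through this list. Let $w_j$ be the multiplicity of $j$ in $S_*$. Then
\begin{equation}\label{gain}
\sum_{j\in S_*}j=rN,\qquad\sum_{j\in S_*}|j|^{2p}=\lambda_p^m(rN)^{2p}\quad(p\ge1).
\end{equation}
The inputs are $S_*$. The outputs are $o_*:=rN$ and $0$, the latter $r-1$ times.

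Let $\ell^i,\ell^*\in\Z^\Z$ be the multiplicity of the outputs minus that of the inputs. Put $\cG=\{\ell^0,\dots,\ell^r,\ell^*\}$. Every $\ell\in\cG$ satisfies
\[
\sum_j\ell_j=\sum_j j\ell_j=\sum_j j^2\ell_j=0 .
\]
Let $\cM$ be the $\Z$-module generated by $\cG$, and let $\Lambda$ be the union of $\Lambda_0$ and the supports of the elements of $\cG$. A mode of $\Lambda\setminus\Lambda_0$ belongs to exactly one resonance, and each $z^\ell$, $\ell\in\cG$, has at least four factors in such modes. We write $o(\ell)$ for the output $o_i$ or $o_*$; note that $\ell_{o(\ell)}=1$. Mode $-1$ takes part in no resonance. It will carry most of the mass, which simplifies the twist.

\section{Small divisors and normal form}

Let $\mathcal N$ be the set of $k\in\Z^\Z\setminus\cM$ such that $\sum|k_j|\le2R$, $\sum k_j=\sum jk_j=0$, and
\[
\sum_{j\notin\Lambda}|k_j|=\Big|\sum_{j\notin\Lambda}k_j\Big|\le2 .
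\]
We consider three conditions on the potential and the configuration.
\begin{enumerate}
\item[(C1)] $\big|\omega\cdot\ell+gJ\sum_{j\in\Lambda_0}\ell_j\big|\le\e^{n+1}$ for every $\ell\in\cG$.
\item[(C2)] $\eta\le V_{lN}-V_0\le2\eta$ for $0<|l|<r$.
\item[(C3)] $|\omega\cdot k|\ge\gamma$ for every $k\in\mathcal N$.
\end{enumerate}
Write $z=(z_\Lambda,z_\perp)$. A factor $z_j$ or $\bar z_j$ is called \emph{outer} if $j\notin\Lambda$.

\begin{prop}[Resonant normal form]\label{NF}
Assume {\rm(C3)}. There is an analytic symplectic map $\Phi$, defined together with its inverse for $\|z\|_{\ell^1}\le\e^{1/3}$, such that
\[
H\circ\Phi=H_2+Z(z_\Lambda)+Y+\mathcal R
\]
and the following hold.
\begin{enumerate}
\item $\Phi$ commutes with phase rotations, translations and $(z_j)\mapsto(\bar z_j)$. For each fixed $s\ge0$ we have $|\Phi^{\pm1}(z)-z|_s\lesssim\|z\|_{\ell^1}^2|z|_s$.
\item $Z$ and $Y$ belong to $\mathcal P_2\oplus\dots\oplus\mathcal P_R$. Their coefficients, and the Taylor coefficients of $\Phi$ up to degree $2R$, are $\lesssim1$. Moreover $\|X_{\mathcal R}(z)\|_{\ell^1}\lesssim\|z\|_{\ell^1}^{2R+1}$.
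\item Every monomial of $Y$ has at least two outer factors. If it has exactly two, they are of the form $z_j\bar z_l$.
\item $Z=\sum_{k\in\cM}Z_k(I)z^k$ with real polynomials $Z_k=Z_{-k}$. Up to terms of degree at least $2n_0-1$ in $I$, the polynomial $Z_0$ is the average over all phases of $\frac1{2\pi}\int F(|z|^2)\,dx$, restricted to $\C^\Lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
We treat the degrees $2d$, $d=2,\dots,R$, in turn. Let $G_d$ be the sum of the monomials of degree $2d$ in the current Hamiltonian which are allowed neither in $Z$ nor in $Y$. Their harmonics lie in $\mathcal N$. By (C3) there is $\chi_d\in\mathcal P_d$ with $\{H_2,\chi_d\}=-G_d$ and $\|\chi_d\|\le\gamma^{-1}\|G_d\|$. We compose with the time one map of its flow $\Phi_d^\tau$. This removes $G_d$ and changes only terms of higher degree.

By \eqref{alg}, all the coefficients produced are $\lesssim1$. The flows are analytic on an $\ell^1$-ball of radius $c\gamma^C$, and Gronwall's lemma gives the bound in (1). Since
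\[
H_2\circ\Phi_d^1-H_2=-\int_0^1G_d\circ\Phi_d^\tau\,d\tau,
\]
the vector field of $H\circ\Phi-H_2$ is analytic and bounded on a complex ball of radius $c\gamma^C$. Cauchy's estimates then bound its Taylor remainder $X_{\mathcal R}$.

The coefficients of $H$ are real. By induction those of $\chi_d$ are imaginary and those of the new Hamiltonian are real. This gives the symmetry under conjugation and $Z_k=Z_{-k}$. Finally, a bracket of two nonquadratic terms has degree at least $4n_0-2$. Below that degree, the monomials which are not removed keep their original coefficients.
\end{proof}

\begin{lemma}[Reduction to $\Lambda$]\label{red}
Assume {\rm(C3)}. Let $z(0)\in\C^\Lambda$ satisfy $|z(0)|_1\le C\e^{1/2}$. The solution $u$ with $u(0)=\Phi(z(0))$ is smooth and global, and $z=\Phi^{-1}(u)$ satisfies
\[
\dot z_\Lambda=X_{H_2+Z}(z_\Lambda)+O(\e^R)\qquad\text{for }|t|\le\e^{-R/4}.
\]
\end{lemma}

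\begin{proof}
The datum is smooth by Proposition \ref{NF}(1). Conservation of mass and energy gives $|u(t)|_1\le C\e^{1/2}$ for all $t$. So $u$ is global and smooth, and $z(t)$ is defined and obeys the same bound.

The functions $H_2$ and $Z$, and the monomials of $Y$ with two outer factors, commute with $|z_\perp|_0^2$. By Young's inequality, the other monomials of $Y$ contribute $\lesssim\|z\|_{\ell^1}\|z_\perp\|_{\ell^1}|z_\perp|_0^2$ to its derivative. Since $\|z_\perp\|_{\ell^1}\le C|z_\perp|_0^{1/2}|z|_1^{1/2}$, for small $\e$ we obtain
\[
\frac d{dt}|z_\perp|_0\le|z_\perp|_0^{3/2}+\e^R .
\]
A bootstrap gives $|z_\perp|_0\le2\e^{3R/4}$ for $|t|\le\e^{-R/4}$. The $\Lambda$-components of $X_Y$ are $\lesssim|z_\perp|_0^2$, and those of $X_{\mathcal R}$ are $O(\e^R)$.
\end{proof}

\section{Twist and coupling constants}

In this section we assume (C1) and (C3).

\subsection{The twist}
Let $h(I)=\omega\cdot I+Z_0(I)$. We always take $I_{-1}=\e$.

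\begin{lemma}\label{twist}
For $\ell\in\cG$ and complex actions with $|I_j|\le2J$, $j\ne-1$,
\[
\ell\cdot\nabla h(I)=\omega\cdot\ell+g\,\ell\cdot I+o(gJ),\qquad
\partial_{I_j}(\ell\cdot\nabla h)=g\,\ell_j+o(g)\quad(j\ne-1).
\]
\end{lemma}

\begin{proof}
Put $X=\sum_{j\ne-1}I_j$. By the multinomial formula, the phase average of $|z|^{2k}$ is
\[
\e^k+k^2\e^{k-1}X+\binom k2^2\e^{k-2}\Big(2X^2-\sum_{j\neq-1}I_j^2\Big)+\dots
\]
The dots stand for terms at least cubic in the $I_j$, $j\neq-1$. The derivative $\ell\cdot\nabla$ annihilates $X$ and $I_{-1}$. So the term $k=n_0$ contributes $g\,\ell\cdot I+O(gJ^2/\e)$, and the larger values of $k$ contribute $O(g\e J)$. The rest of $Z_0$ contributes $\lesssim\e^{2n_0-2}$, which is $o(gJ)$ because $|gJ|\ge c\e^{n_0-1/2}$. This proves the first formula, also for $|I_j|\le3J$. The second follows by Cauchy's estimate.
\end{proof}

The linear map $(I_0,I_{s_0},\dots,I_{s_r})\mapsto(\ell\cdot I)_{\ell\in\cG}$ is invertible and independent of $\e$. Lemma \ref{twist}, (C1) and the contraction principle therefore give the following \emph{tuning statement}. Prescribe real values $o(J)$ for the actions outside $\Lambda_0$, and real numbers $d_\ell=o(J)$. Then the equations
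\begin{equation}\label{tune}
\ell\cdot\nabla h(I)=g\,d_\ell\qquad(\ell\in\cG)
\end{equation}
have a unique solution with $I_0,I_{s_i}\in[J/2,3J/2]$. These actions are $J(1+o(1))$, and they are uniformly Lipschitz in the prescribed data. Let $I^\flat$ be the solution when all the data vanish. The \emph{coupling constants} are
\[
\Theta_\ell=Z_\ell(I^\flat)\qquad(\ell\in\cG).
\]
Clearly $\Theta_\ell\lesssim1$. We need lower bounds.

\subsection{Nonlinearities which are not cubic}
Let $U$ be the restriction of $\Phi$ to $\C^\Lambda$. For a monomial $\fm$ of harmonic $k$ put $\pi(\fm)=\sum jk_j$ and $\omega(\fm)=\omega\cdot k$. By the symmetries of $\Phi$,
\[
U=\sum_\fm U_\fm\,\fm\,e^{\im\pi(\fm)x},
\]
where $U_\fm\in\R$ and the sum is over the monomials with $\sum k_j=1$. Let $[\,\cdot\,]_\fm$ denote the coefficient of $\fm\,e^{\im\pi(\fm)x}$. The field $X_Y$ vanishes on $\C^\Lambda$. Hence $U$ carries $X_{H_2+Z}$ to $X_H$ below degree $2R$, that is,
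\begin{equation}\label{inv}
\big(\omega(\fm)-\omega_{\pi(\fm)}\big)U_\fm=\big[F'(|U|^2)U\big]_\fm-\Big[\sum_{j\in\Lambda}\big(\partial_{\bar z_j}Z\,\partial_{z_j}U-\partial_{z_j}Z\,\partial_{\bar z_j}U\big)\Big]_\fm .
\end{equation}
We call $\omega(\fm)-\omega_{\pi(\fm)}$ the \emph{denominator} of $\fm$.

\begin{lemma}\label{noncubic}
Assume that $f$ is not linear, that $\eta\le\eta_0(f,m)$, and that {\rm(C2)} also holds. Then $|\Theta_\ell|\ge c$ for all $\ell\in\cG$.
\end{lemma}

\begin{proof}
Since $\Theta_\ell-Z_\ell(0)\lesssim\e$, it suffices to bound $Z_\ell(0)$ from below. Put $\fm_\ell=z^{-\ell}/\bar z_{o(\ell)}$.

Consider a monomial of degree at least four with harmonic in $\cM$. Suppose that deleting one of its factors leaves a divisor of $\fm_\ell$. The harmonic is not zero, since $\fm_\ell$ contains no action. It involves no other element of $\cG$, since that would bring four factors foreign to $\ell$. So it is a nonzero multiple of $\ell$. Comparing degrees, the monomial is $z^{-\ell}$ and the deleted factor is $\bar z_{o(\ell)}$.

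Let now $\fm$ be a proper divisor of $\fm_\ell$ or of $\overline{\fm_\ell}$, of degree at least three. By the preceding paragraph, the last term of \eqref{inv} vanishes for $\fm$, and (C3) applies to its denominator. For $\fm=\fm_\ell$ the last bracket equals $Z_\ell(0)$, and the denominator is $-\omega\cdot\ell=O(J)$. Therefore
\begin{equation}\label{top}
Z_\ell(0)=\big[F'(|U|^2)U\big]_{\fm_\ell}+o(1).
\end{equation}

\emph{The modulators.} A cubic divisor $\fm$ has the form $z_jz_{j'}\bar z_l$, where $j,j'$ are inputs and $l$ is an output, or conversely. Its denominator is $-2(j-l)(j'-l)+O(1)$, which has modulus at least $cA_i^2$. Below degree $2n-1$ only $F_2$ enters \eqref{inv}. By induction, $U_\fm\lesssim A_i^{-2}$ for all proper divisors of degree at least three. So only the linear part of $U$ matters in \eqref{top}, and
\[
Z_{\ell^i}(0)=n^2(n-1)^2F_n+o(1).
\]

\emph{The main resonance.} For a nonempty sub-multiset $S\subset S_*$ let $z^S=\prod_{j\in S}z_j$ and $\Sigma_S=\sum_{j\in S}j$. The monomials that matter are $z^S\bar z_0^{|S|-1}$ and $\overline{z^S}z_0^{|S|+1}$. Call $S$ \emph{resonant} if $\Sigma_S^2=\sum_{j\in S}j^2$. Singletons are resonant, and a resonant $S$ has $\Sigma_S\ne0$. It follows that a resonant set is never the union of two resonant sets.

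Monomials of the second kind, and those of the first kind with nonresonant $S$, have denominators of modulus at least $N^2/2$. If $S\neq S_*$ is resonant and $|S|>1$, then $|S|\ge3$ and $0<|\Sigma_S|<rN$. By (C2) its denominator satisfies
\[
d_S=\sum_{j\in S}(V_j-V_0)-(V_{\Sigma_S}-V_0)\in[\eta,2r\eta].
\]
Write $U_S$ for the coefficient of $z^S\bar z_0^{|S|-1}$. By induction, the $U_S$ with resonant $S$ are $O(1)$, and all the other coefficients just listed are $O(N^{-2})$. Thus, for such $S$,
\[
d_SU_S=\sum_{k\ge n}kF_k\sum_{S_1+\dots+S_k=S}U_{S_1}\cdots U_{S_k}+O(N^{-2}),
\]
where the inner sum runs over ordered decompositions into resonant multisets. By \eqref{top}, the same right hand side for $S=S_*$ equals $Z_{\ell^*}(0)+o(1)$.

Iterating, we obtain a sum over trees of decompositions. A tree with $v$ branching vertices contributes a factor $kF_k$ for each vertex with $k$ children, and $v-1$ factors $d_S^{-1}>0$. We have $v\le v_*:=(r-1)/(n-1)$, with equality exactly when every vertex has $n$ children. All trees with $v=v_*$ contribute with the sign of $F_n^{v_*}$. At least one exists: split $S_*$ according to $t_1$, then $t_2$, and so on. Hence
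\[
|Z_{\ell^*}(0)|\ge|nF_n|^{v_*}(2r\eta)^{1-v_*}-C(f,m)\,\eta^{2-v_*}-o(1).
\]
This is bounded below when $\eta$ is small.
\end{proof}

\subsection{The cubic nonlinearity}
For the cubic equation the preceding argument gives nothing. We show instead that $\Theta_\ell$ varies with one further coefficient of the potential, by a formula of Hellmann--Feynman type. Here $n=r=3$.

\begin{lemma}\label{cubic}
Let $f$ be linear and $\ell\in\cG$. Put $j=4A_i-s_i$ if $\ell=\ell^i$, and $j=4N$ if $\ell=\ell^*$. Freeze all $V_l$, $l\ne j$, so that {\rm(C1)} holds. On every interval of values of $V_j$ on which {\rm(C3)} holds,
\[
\partial\Theta_\ell/\partial V_j\ge c\,\e^{4b}.
\]
\end{lemma}

\begin{proof}
Write $\partial=\partial/\partial V_j$, and let $A$ stand for $A_i$ or $N$. We have
\[
\partial\Phi^1_d=D\Phi_d^1\cdot X_{\tilde\chi_d},\qquad\tilde\chi_d=\int_0^1\partial\chi_d\circ\Phi_d^\tau\,d\tau .
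\]
It follows that $\partial\Phi=D\Phi\cdot X_\chi$ for a real valued Hamiltonian $\chi$, whose Taylor coefficients up to degree $2R$ are imaginary and $\lesssim1$. In particular $\chi$ has no terms of harmonic zero. Differentiate $H\circ\Phi$ and restrict to $\C^\Lambda$. Since $\partial H=|u_j|^2$ and $j\notin\Lambda$, we obtain
\begin{equation}\label{HF}
\partial Z=|U_j|^2+\{H_2+Z,\chi|_{\C^\Lambda}\}\qquad\text{up to degree }2R .
\end{equation}
Here $U_j$ is the $j$-th Fourier coefficient of $U$.

The \emph{weight} of a monomial is the number of its factors with index outside $\Lambda_0$. The distance from $j$ to $\Lambda\cup(-\Lambda)$ is at least $cA$. By momentum conservation, every monomial of $U_j$ has weight at least two. Also, the bracket of two monomials with nonzero harmonics in $\cM$ has weight at least $4+4-2=6$.

The part of \eqref{HF} of harmonic zero now shows that $\partial Z_0$ contains only monomials of weight at least four. So the equations defining $I^\flat$ do not change with $V_j$, and $\partial I^\flat=0$.

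Next take the terms of \eqref{HF} of harmonic $-\ell$ and weight four. In the bracket, only the pairing of $h$ with the harmonic $-\ell$ of $\chi$ contributes. This contribution contains the factor $\ell\cdot\nabla h$, which vanishes at $I^\flat$. Let $q(I)z^{-\ell}$ be the part of $|U_j|^2$ of harmonic $-\ell$ and degree at most $2R$. Then
\[
\partial\Theta_\ell-q(I^\flat)\lesssim\e^{R-2}.
\]

The four factors of $z^{-\ell}$ outside $\Lambda_0$ carry the momenta $2A$, $2A$, $-A$, $-3A$, up to $O(1)$. Only the first two add up to $j+O(1)$. So $q(I^\flat)$ is a sum of products of two coefficients of $U_j$. One monomial contains the first two factors, and the other contains the conjugates of the last two. Both have denominator $-8A^2(1+o(1))$. By \eqref{inv} these coefficients are $\lesssim A^{-2}$, and thus $q(I^\flat)-q(0)\lesssim\e A^{-4}$.

Finally, $q(0)$ is a single product of two cubic coefficients. The monomials are $z_{2A-s_i}z_{2A}\bar z_0$ and $z_{3A-s_i}z_{s_i}\bar z_{s_i-A}$, with $s_i$ replaced by $0$ when $\ell=\ell^*$. By \eqref{inv}, each coefficient is $2F_2$ or $4F_2$ divided by its denominator. Hence $q(0)\ge cA^{-4}$. We conclude because $A\le C\e^{-b}$ and $R\ge40rb$.
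\end{proof}

\subsection{Choice of the configuration}
Put $\Gamma=\e^{5b}$ if $f$ is linear, and $\Gamma=\e$ otherwise.

\begin{prop}\label{select}
For almost every $V$ there is $\eta>0$ with the following property. For all sufficiently small $\e\in2^{-\N}$, some configuration satisfies {\rm(C1)--(C3)} and $|\Theta_\ell|\ge\Gamma$ for all $\ell\in\cG$.
\end{prop}

The proof is in Appendix \ref{meas}.

\section{Cancellation of the twist and abstract drift}

\subsection{The model}
We use canonical pairs $(P_i,\phi_i)$, $0\le i\le r$, and $(Q,\psi)$. Thus $\dot P=-\partial_\phi\mathcal H$ and $\dot\phi=\partial_P\mathcal H$, and likewise for $(Q,\psi)$. For $x_i>0$ and $\bD=(\Delta,D_0,\dots,D_r)$ define
\[
\cK_\infty=\Delta Q+\frac12\Big|\sum_iP_i\ell^i+Q\ell^*\Big|^2+\sum_i4D_ix_i^2\Big(\sqrt{1+\frac{P_i}{x_i}}\,\cos\phi_i-1-\frac{P_i}{2x_i}\Big).
\]
The squared Euclidean norm equals
\[
\Big((n-2)\sum_iP_i+(r-1)Q\Big)^2+\rho\sum_iP_i^2+\rho_*Q^2,
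\]
where $\rho=(n-2)^2+4$ and $\rho_*=1+\sum w_j^2$. In particular it does not depend on the configuration. At the origin the Hessians of $\cK_\infty$ in $P$ and in $\phi$ are
\[
\cA_\infty=\operatorname{diag}(\rho-D_i)+(n-2)^2\mathbf 1\mathbf 1^{T},\qquad\cB_\infty=-\operatorname{diag}(4D_ix_i^2).
\]
If $\cA_\infty$ is invertible, the function $P\mapsto\cK_\infty(P,0,Q)$ has a unique critical point near $0$ for small $Q$. Let $E_\infty(Q)$ be the critical value.

\begin{lemma}[Cancellation of the twist]\label{flat}
There are $x_0,\dots,x_r>0$ and $\bD^*$, with all $D_i^*\ne0$, such that $\cA_\infty$ is positive definite at $\bD^*$ and the map
\[
\bD\mapsto\big(E_\infty'(0),\dots,E_\infty^{(r+2)}(0)\big)\in\R^{r+2}
\]
vanishes at $\bD^*$ and has invertible differential there.
\end{lemma}

\begin{proof}
Take $x_i=i$ for $i\ge1$, and put $\vartheta=1/x_0$. At $\phi=0$ the last sum in $\cK_\infty$ is $\sum D_ix_i^2\varphi(P_i/x_i)$, where
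\[
\varphi(v)=4\sqrt{1+v}-4-2v=\sum_{k\ge2}\varphi_kv^k=-\frac{v^2}2+\frac{v^3}4-\cdots
\]
and no $\varphi_k$ vanishes. This expression is analytic in $\vartheta$ at $\vartheta=0$.

Start from $\vartheta=0$ and $\Delta=D_1=\dots=D_r=0$, where $\cK_\infty(P,0,Q)$ is quadratic. Put $\kappa_i=\rho-D_i$ and $\Sigma=1+(n-2)^2\sum_i\kappa_i^{-1}$. The critical point and the critical value are
\[
P_i=\varsigma_iQ,\quad\varsigma_i=-\frac{(n-2)(r-1)}{\kappa_i\Sigma},\qquad
E_\infty=\frac12\Big(\rho_*+\frac{(r-1)^2}{\Sigma}\Big)Q^2 .
\]
There is a unique $D_0>\rho$ for which $\Sigma=-(r-1)^2/\rho_*$, and then $E_\infty\equiv0$. The matrix $\cA_\infty$ has at most one nonpositive eigenvalue, since only $\kappa_0$ is negative. Its determinant $\Sigma\prod\kappa_i$ is positive. So $\cA_\infty$ is positive definite.

The derivative of a critical value with respect to a parameter is the derivative of the function at the critical point. As $\varsigma_1=\dots=\varsigma_r$, at our starting point we get
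\begin{gather*}
\partial_\Delta E_\infty=Q,\qquad\partial_{D_0}E_\infty=-\tfrac12\varsigma_0^2Q^2,\qquad\partial_\vartheta E_\infty=\tfrac14D_0\varsigma_0^3Q^3,\\
\partial_{D_i}E_\infty=\sum_{k\ge2}\varphi_k\varsigma_1^k\,i^{2-k}Q^k\qquad(1\le i\le r).
\end{gather*}
The differential in $\bD$ is therefore block triangular. Up to nonzero factors, its last block is the Vandermonde matrix $(i^{2-k})$, $1\le i\le r$, $3\le k\le r+2$. So the differential is invertible, and the implicit function theorem gives a curve of zeros $\bD(\vartheta)$.

The derivatives $D_i'(0)$, $i\ge1$, solve $\sum_iD_i'(0)\,i^{2-k}=c_1\delta_{k3}$ for $3\le k\le r+2$, with $c_1\ne0$. If one of them vanished, the equations with $k\ge4$ would force all of them to vanish, contradicting the equation with $k=3$. Hence any sufficiently small $\vartheta>0$ will do.
\end{proof}

From now on the $x_i$ and $\bD^*$ are fixed.

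\subsection{The drift}
Let $\sigma,\mu>0$ tend to zero with $\mu\le\sigma^{3/2}$. Put $\zeta=(P,\phi)$ and $y=Q/\sigma$. On the domain $\mathcal D=\{|\zeta|\le c,\ y_0/2\le y\le3/4\}$ consider
\begin{equation}\label{abs}
\mathcal H=E(Q)+\tfrac12\cA(Q)P\cdot P+\tfrac12\cB(Q)\phi\cdot\phi+\cK_3(\zeta,Q)+\mu\cW(\zeta,y,\psi).
\end{equation}
We make the following assumptions.
\begin{enumerate}
\item[(a)] The symmetric matrices $\cA,\cB$ are bounded in $C^1$, with $\cA\ge c$ and $|\det\cB|\ge c$. The first derivatives of $\cK_3$ are $O(|\zeta|^2)$.
\item[(b)] $E'(Q)=o(\mu/\sigma)$.
\item[(c)] $\cW$ is bounded in $C^2$, and $\cW(0,y,\psi)\to W(y)\cos\psi$ in $C^1$, where $W(y)=y^{1/2}(1-y)^{r/2}$.
\end{enumerate}
Set $\kappa=\mu/\sigma$ and $\tau_1=\kappa^{-1}\int_{y_0}^{1/2}dy/W(y)$.

\begin{prop}[Abstract drift]\label{drift}
Suppose that from each point of $\mathcal D$ with $(y,\psi)=(y_0,\pi/2)$ there starts a $C^1$ curve, depending continuously on that point. Suppose that these curves solve Hamilton's equations for $\mathcal H$, with an error $O(\mu^3)$, as long as they stay in $\mathcal D$ and $0\le\tau\le\tau_1$. Then one of them stays in $\mathcal D$ up to time $\tau_1$ and has $y(\tau_1)=\frac12+o(1)$.
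\end{prop}

\begin{proof}
Put $\varrho=\mu\sigma^{-1/2}$, so that $\varrho^2=\mu\kappa$ and $\mu=o(\varrho)$. As long as $|\zeta|\le C\varrho$,
\[
\dot y=\kappa\big(W(y)\sin\psi+o(1)\big),\qquad\dot\psi=\kappa\big(W'(y)\cos\psi+o(1)\big).
\]
By Gronwall's lemma in the time $\kappa\tau$, the pair $(y,\psi)$ stays $o(1)$-close to the solution of the limit system. That solution has $\psi\equiv\pi/2$, and its $y$ increases from $y_0$ to $\frac12$ in time $\tau_1$. So it remains to find a curve with $|\zeta|\le C\varrho$ on $[0,\tau_1]$.

In this region
\[
\dot\zeta=\mathcal L(Q)\zeta+G(y,\psi)+O(\varrho^2),\qquad\mathcal L(P,\phi)=(-\cB\phi,\cA P),
\]
where $G=O(\mu)$ in $C^1$. Let $\mathcal C=\cA^{1/2}\cB\cA^{1/2}$, and use the variables $X_1=|\mathcal C|^{1/2}\cA^{-1/2}\phi$ and $X_2=\cA^{1/2}P$. For frozen $Q$ the linear system becomes
\[
\dot X_1=|\mathcal C|^{1/2}X_2,\qquad\dot X_2=-\operatorname{sgn}(\mathcal C)|\mathcal C|^{1/2}X_1 .
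\]
On the positive spectral subspace of $\mathcal C$ this system is skew-symmetric. On the negative one, $X_1+X_2$ expands and $X_1-X_2$ contracts. Choose orthonormal bases of the two subspaces which are $C^1$ in $Q$. We obtain a matrix $S(Q)$, bounded in $C^1$ together with its inverse, such that
\[
S\mathcal LS^{-1}=\operatorname{diag}(L_u,L_s,L_c),\qquad L_u\ge c,\quad L_s\le-c,\quad L_c^T=-L_c .
\]
Set $\xi=(\xi_u,\xi_s,\xi_c)=S(\zeta+\mathcal L^{-1}G)$. Since $\dot Q=O(\mu)$ and $\dot y,\dot\psi=O(\kappa)$,
\[
\dot\xi=\operatorname{diag}(L_u,L_s,L_c)\,\xi+O(\varrho^2).
\]

Start with $\xi_s=\xi_c=0$ and $|\xi_u|\le\varrho$. As long as $|\xi_u|\le\varrho$ and $\tau\le\tau_1$, a bootstrap gives
\[
|\xi_s|+|\xi_c|\le C\varrho^2\tau_1=O(\mu)=o(\varrho).
\]
When $|\xi_u|=\varrho$ we have $\frac d{d\tau}|\xi_u|\ge c\varrho-C\varrho^2>0$. We now apply Wa\.zewski's argument. If every such curve reached $|\xi_u|=\varrho$ before time $\tau_1$, the first time at which this happens would be continuous in the initial point. The exit point would then define a retraction of the ball $|\xi_u|\le\varrho$ onto its boundary, which is impossible.
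\end{proof}

\section{Proof of Theorem \ref{thmC}}

Take $R=\lceil40rbp\rceil$. Only countably many triples $(m,b,R)$ occur, so almost every $V$ satisfies Proposition \ref{select} for all of them. Fix such a $V$, a small $\e$, and a configuration given by that proposition. All the estimates below are uniform in $B\in[\e^{1/2},\e^{-1}]$.

\subsection*{Step 1: the amplitudes}
Define
\[
\alpha=\e^{3ap},\qquad\nu=\alpha^{n/2},\qquad\beta=B(rN)^{-2p},\qquad\sigma=\beta/\nu .
\]
For $\bD$ in a small neighborhood of $\bD^*$ define $\alpha_i>0$ and $\mu>0$ by
\begin{align}
|\Theta_{\ell^i}|\,J^{\frac{n-1}2}\alpha_i^{\frac n2}&=2|D_i|x_i^{3/2}|g|\nu^{3/2},\label{alphai}\\
|g|\nu^2\mu&=2|\Theta_{\ell^*}|\,J^{\frac{r-1}2}\beta^{\frac{r+1}2}\prod_jw_j^{w_j/2}.\label{mu}
\end{align}
The following inequalities are checked in Appendix \ref{const}:
\begin{gather}
\sqrt\alpha\le\Gamma J^r,\qquad\e^{3bp}\le\beta\le\nu^4,\qquad\beta N^2\le\e,\label{s1}\\
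\nu=o(\alpha_i),\qquad\alpha_i\le\alpha,\label{s2}\\
\beta^{\frac{r+2}2}\le\mu\le\sigma^{3/2},\qquad\sigma^{r+3}=o(\mu).\label{s3}
\end{gather}

We define a vector of actions $I^0=I^0(\bD)$ as follows.
\begin{itemize}
\item Mode $-1$ has action $\e$.
\item Each input of the $i$-th modulator has action $\alpha_i$, and $o_i$ has action $x_i\nu$.
\item Each $j\in S_*$ has action $w_j\beta$, and $o_*$ has action $0$.
\item The actions of the modes $0,s_0,\dots,s_r$ solve \eqref{tune} with $d_{\ell^i}=-2D_ix_i\nu$ and $d_{\ell^*}=\Delta\nu$.
\end{itemize}
Then $I^0$ is continuous in $\bD$, and $I^0-I^\flat=O(\alpha)$.

\subsection*{Step 2: the reduced Hamiltonian}
Write $z_j=\sqrt{I_j}\,e^{-\im\theta_j}$ for $j\in\Lambda$, and introduce
\[
I=I^0+\nu\Big(\sum_iP_i\ell^i+Q\ell^*\Big)+\iota,\qquad\phi_i=\ell^i\cdot\theta,\qquad\psi=\ell^*\cdot\theta,
\]
where $\iota$ vanishes at the modes $o(\ell)$, $\ell\in\cG$. The flow of $H_2+Z$ preserves $\iota$. For $\iota=0$, and in the time $\tau=g\nu t$, it is generated in the variables $(P,\phi,Q,\psi)$ by
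\[
\frac{H_2+Z-h(I^0)}{g\nu^2}=\cK(P,\phi,Q)+\mu\cW(P,\phi,y,\psi),\qquad y=Q/\sigma .
\]
Here $\cK$ collects the harmonics $k=\sum k_i\ell^i+k_*\ell^*$ with $k_*=0$. It is even in $\phi$. The modes of $S_*$ and $o_*$ enter $\cK$ only through polynomials in their actions. So $\cK$ is analytic in $(P,\phi,Q)$ on a fixed complex neighborhood of the origin, although only $0<Q<\sigma$ is physically meaningful. We compute its limit on that neighborhood.

By Taylor's formula, Lemma \ref{twist} and the choice of the $d_\ell$, the harmonic $0$ contributes
\[
\Delta Q-\sum_i2D_ix_iP_i+\frac12\Big|\sum_iP_i\ell^i+Q\ell^*\Big|^2+o(1).
\]
Next, $Z_\ell(I)-\Theta_\ell\lesssim\alpha$, so \eqref{s1} gives $Z_\ell(I)=\Theta_\ell(1+o(1))$ for $\ell\in\cG$. By \eqref{alphai} and \eqref{s2}, the harmonics $\pm\ell^i$ contribute
\[
\pm4D_ix_i^2\sqrt{1+P_i/x_i}\,\cos\phi_i+o(1).
\]
Shifting $\phi_i$ by $\pi$ if necessary, we make the sign positive; $\cK$ remains even. Finally, each unit of $|k_i|$ brings a factor $O(\alpha^{n/2}\nu^{1/2})=O(\nu^{3/2})$ from the modes of the $i$-th modulator. So the harmonics with $\sum|k_i|\ge2$ contribute $\lesssim\nu/|g|$, which tends to zero. Up to an additive constant, we have shown that
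\begin{equation}\label{conv}
\cK\to\cK_\infty\qquad\text{uniformly in }(P,\phi,Q,\bD).
\end{equation}

For $\cW$ we take $y$ in a fixed complex neighborhood of $[y_0/2,3/4]$, and $\psi$ in a fixed strip. The action of $j\in S_*$ is $w_j\beta(1-y)$, and that of $o_*$ is $\beta y$. By \eqref{mu}, and after a possible shift of $\psi$ by $\pi$, the harmonics $\pm\ell^*$ contribute $W(y)\cos\psi+o(1)$ to $\cW$. Every other term of $Z$ with $k_*\ne0$ is $\lesssim\beta^{(r+1)/2}\nu$. Its contribution to $\cW$ is $\lesssim\nu\,\Gamma^{-1}J^{-(r-1)/2}$, which tends to zero by \eqref{s1}. Hence $\cW\to W(y)\cos\psi$, together with all derivatives.

\subsection*{Step 3: choice of the parameters}
By \eqref{conv}, the function $P\mapsto\cK(P,0,Q)$ has a nondegenerate critical point $P_*(Q)$, with critical value $E(Q)$. Both are analytic and bounded on a fixed disc, and continuous in $\bD$. The map
\[
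\bD\mapsto\big(E'(0),\dots,E^{(r+2)}(0)\big)
\]
converges uniformly to the local diffeomorphism of Lemma \ref{flat}. By Brouwer's degree it has a zero $\bD=\bD^*+o(1)$, which we now fix. For $|Q|\le\sigma$, Cauchy's estimate and \eqref{s3} give
\[
E'(Q)=O(\sigma^{r+2})=o(\mu/\sigma).
\]

Now replace $P$ by $P-P_*(Q)$ and $\psi$ by $\psi+P_*'(Q)\cdot\phi$, keeping $\phi$ and $Q$. This change is canonical. Since $\cK$ is even in $\phi$, the Hamiltonian takes the form \eqref{abs}, with $\cA$ and $\cB$ close to $\cA_\infty$ and $\cB_\infty$. Assumptions (a), (b) and (c) all hold.

\subsection*{Step 4: back to the PDE}
Take a point of $\mathcal D$ with $(y,\psi)=(y_0,\pi/2)$. Let $z(0)\in\C^\Lambda$ have these coordinates, $\iota=0$, and $\theta_j=0$ at all the modes other than the $o(\ell)$. By \eqref{gain} and \eqref{s1},
\begin{equation}\label{init}
|z(0)|_1^2\le C\e,\qquad|z(0)|_p^2\le C\e+(\lambda_p^m+y_0)B .
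\end{equation}
Here we used that the modulators contribute $O(\alpha\e^{-2ap})=O(\e)$. So Lemma \ref{red} applies. By \eqref{mu} and \eqref{s1}, the physical time corresponding to $\tau_1$ is
\[
T=\frac{\tau_1}{|g|\nu}\le C\,\Gamma^{-1}(J\beta)^{-\frac{r-1}2}\le\beta^{-r}\le\e^{-3rbp}\le\e^{-R/4}.
\]

In $\mathcal D$ all the actions are at least $c\beta$. The error in Lemma \ref{red} therefore changes $\dot I$ and $\dot\theta$ by $O(\e^R\beta^{-1})$, and $|\iota|\le\e^{R/2}$ up to time $T$. The effect of $\iota$ on $\dot I$ and $\dot\theta$ is $\lesssim\beta^{-2}\e^{R/2}$. The rescaling multiplies these errors by at most $C(|g|\nu^2)^{-1}\le\beta^{-1}$. Altogether, the PDE solves Hamilton's equations for \eqref{abs} with an error at most $\e^{R/2}\beta^{-4}$. This is at most $\mu^3$, by \eqref{s1}, \eqref{s3} and the choice of $R$.

The solutions depend continuously on their data, so Proposition \ref{drift} applies. It yields a solution with $y=\frac12+o(1)$ at time $t=\operatorname{sgn}(g)\,T$. At that time
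\[
|z|_p^2\ge(rN)^{2p}\beta y=\big(\tfrac12+o(1)\big)B .
\]
By Proposition \ref{NF}(1), $|u|_p=(1+o(1))|z|_p$ at all times. Together with \eqref{init} and $\e=o(B)$, this gives the two bounds of the theorem. If $g<0$, we apply the time reversal. \qed

\section{Proof of Theorems \ref{thmA} and \ref{thmB}}

Let $f$ not be linear, and let $p>1$ and $K>1$. Since $\lambda_p<1$, we can choose $m$ and $y_0$ with
\begin{equation}\label{choice}
6K^2(\lambda_p^m+y_0)\le1 .
\end{equation}
Given $\delta>0$, put $B=3K^2\delta^2$. For every sufficiently small $\e$ with $B\in[\e^{1/2},\e^{-1}]$, Theorem \ref{thmC} gives a solution with $|u(0)|_p\le\delta$ and $|u(T)|_p\ge K\delta$. As $K$ and $\delta$ are arbitrary, this proves Theorem \ref{thmB}(1). When $\delta$ is small we may take $\delta^4/2<\e\le\delta^4$. Then $T\le\delta^{-15rbp}$, which proves Theorem \ref{thmB}(2).

For Theorem \ref{thmA} take $K=10$ and $p\ge50$. As $\lambda_p\le\lambda_{50}$, condition \eqref{choice} holds with $m$ and $y_0$ independent of $p$. For $n=3$ we have $\lambda_{50}<10^{-16}$, so $m=1$ is allowed and linear $f$ is included. Moreover $b=4n(r+2)$ does not depend on $p$. Apply the preceding argument with $\delta/2$ in place of $\delta$. In the norm defining $T_p(\delta)$, the solution has size at most $\delta$ initially and at least $5\delta$ at a time $T\le\delta^{-16rbp}$. This is the upper bound. The lower bound follows from \eqref{lower}. \qed

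\appendix

\section{Constants}\label{const}
We verify \eqref{s1}--\eqref{s3} for small $\e$. Recall that $a=r+2$, $r\ge n\ge3$ and $c\e^{n-2}\le|g|\le C$.

\emph{Proof of \eqref{s1}.} If $f$ is not linear, then $\sqrt\alpha\le\e^{3r/2+3}\le\Gamma J^r$. If $f$ is linear, then $a=5$, $b=60$ and $p\ge50$, so $\sqrt\alpha\le\e^{375}\le\e^{304.5}=\Gamma J^3$. Next,
\[
c\,\e^{2bp+1/2}\le\beta\le\e^{2bp-1},\qquad\nu^4=\e^{6nap},
\]
and $b\ge4na$ gives the bounds on $\beta$. Finally $\beta N^2\le\e^{2b(p-1)-1}\le\e$, because $b(p-1)\ge1$.

\emph{Proof of \eqref{s2}.} By \eqref{s1}, $|\Theta_{\ell^i}|J^{(n-1)/2}\ge\sqrt\alpha/J$. As $\nu\le\alpha$, formula \eqref{alphai} gives $\alpha_i^{n/2}\le CJ\nu\le\alpha^{n/2}$. In the other direction,
\[
(\nu/\alpha_i)^{n/2}\lesssim J^{(n-1)/2}\nu^{(n-3)/2}/|g| .
\]
For $n=3$ the right hand side is $O(\e^{1/2})$. For $n>3$ it is $O(\sqrt\nu/|g|)$, which is also bounded by a positive power of $\e$.

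\emph{Proof of \eqref{s3}.} The lower bound on $\mu$ follows from $|\Theta_{\ell^*}|J^{(r-1)/2}\ge\sqrt\alpha\ge\sqrt\beta$ and $|g|\nu^2\le1$. For the upper bound, $r\ge3$ gives $\mu\lesssim\sigma^2/|g|$, while $\sigma\le\nu^3$. Finally $\sigma\le\beta^{3/4}$, so $\sigma^{r+3}=o(\beta^{(r+2)/2})$.

\section{Measure estimates}\label{meas}

\begin{proof}[Proof of Proposition \ref{select}]
It suffices to fix a rational $\eta\le\eta_0$ and to work on the set $\{V_0\le\frac12-3r\eta\}$, since these sets cover almost every $V$. Let $\mathtt n$ be the number of configurations, and put $\mathtt w=\e^{n+1}$. Call a configuration \emph{tuned} if it satisfies (C1) and (C2).

\emph{There are many tuned configurations.} Condition on the $V_j$, $j\in\Lambda_0$. Condition (C1) for $\ell^i$ asks that
\[
V_{nA_i-s_i}-V_{2A_i-s_i}-(n-2)V_{2A_i}-V_{s_i-(n-2)A_i}
\]
lie in a given interval of length $2\mathtt w$ inside $[-n/2,n/2]$. This random variable has a continuous density, positive on $(-\frac{n+1}2,\frac{n+1}2)$. So the event has probability at least $c\mathtt w$. Different admissible values of $A_i$ involve disjoint sets of modes, because $s_i$ is odd and $A_i$ varies by a factor at most $5/4$. These events are therefore independent.

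Condition (C2) has probability $\eta^{2r-2}$. When it holds, (C1) for $\ell^*$ asks that $V_{rN}$ lie in an interval of length $2\mathtt w$ inside $[V_0,V_0+3r\eta]$. So the two conditions together have probability at least $c\mathtt w$. The sets $\{lN:0<|l|\le r\}$ are disjoint for different admissible $N$, and again we have independence.

Each of $A_0,\dots,A_r,N$ has at least $c\e^{-a}$ admissible values, and $\mathtt w\e^{-a}\ge\e^{-1}$. We apply Chebyshev's inequality to each of them. Outside an event of probability $O(\e)$, there are at least $c\,\mathtt w^{r+2}\mathtt n$ tuned configurations.

\emph{Few of them are bad.} Fix a configuration. Conditionally on all the variables other than the $V_{o(\ell)}$, $\ell\in\cG$, condition (C1) has probability at most $(2\mathtt w)^{r+2}$.

An element $k\in\mathcal N$ can violate (C3) only if $|\sum j^2k_j|\le R+1$. The number of such $k$ is bounded independently of $\e$. Indeed, there are boundedly many choices for the restriction of $k$ to $\Lambda$. A single outer index is then determined by the momentum. For two outer indices $j,l$, the sum $j+l$ is determined and $(j-l)^2$ lies in an interval of bounded length.

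For such a $k$ put $k'=k-\sum_{\ell\in\cG}k_{o(\ell)}\ell$. Then $k'\ne0$, and $k'$ vanishes at all the modes $o(\ell)$. Under (C1) we have $|\omega\cdot k-\omega\cdot k'|\le CJ\le\gamma$. The event $|\omega\cdot k'|\le2\gamma$ has probability at most $4\gamma$ and does not involve the $V_{o(\ell)}$. Hence
\[
\mathbb P\big(\text{(C1) holds and (C3) fails}\big)\le C\gamma\,\mathtt w^{r+2}.
\]

If $f$ is not linear, Lemma \ref{noncubic} shows that (C1)--(C3) imply $|\Theta_\ell|\ge\Gamma$. If $f$ is linear, take $\ell$ and $j$ as in Lemma \ref{cubic}. Condition (C1) does not involve $V_j$, and (C3) holds on a bounded number of intervals of values of $V_j$. By that lemma, the values for which (C3) holds and $|\Theta_\ell|<\Gamma$ have measure at most $C\Gamma\e^{-4b}\le\gamma$.

In both cases, the expected number of tuned configurations which violate one of the remaining requirements is at most $C\gamma\,\mathtt w^{r+2}\mathtt n$. By Markov's inequality and the first part, some configuration satisfies all the requirements, except on an event of probability $O(\gamma)$. For $\e=2^{-l}$ we have $\gamma=l^{-2}$, and the Borel--Cantelli lemma completes the proof.
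\end{proof}

\end{document}
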